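\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cT{{\mathcal T}}
\def\R{{\mathbb R}}
\def\one{{\mathbf 1}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]

\numberwithin{equation}{section}

\begin{document}

\title[Unobstructed fully nonlinear elliptic equations]{Unobstructed fully nonlinear elliptic equations on closed Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every hessian quotient equation on a closed Riemannian manifold is solvable up to a multiplicative constant, for any smooth positive right hand side, as soon as one admissible function exists. This answers a question of Delano\"e and Urbas in all dimensions. More generally, the sub-solution condition in the solvability criterion of Guo and Song holds automatically for concave operators satisfying an Osgood type condition, and the latter is also necessary in several natural classes of operators. Without it, the equation is still solvable for a $C^0$-open and dense set of right hand sides.
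\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to remove the sub-solution hypothesis from the existence theory of a large class of fully nonlinear elliptic equations on closed Riemannian manifolds.

Let $\Gamma\subsetneq\R^n$, $n\geq2$, be an open convex symmetric cone containing the positive cone $\Gamma_n$. Following Caffarelli, Nirenberg and Spruck \cite{CNS}, we assume throughout that $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ is symmetric and that
\begin{align}
& f_i=\partial f/\partial\lambda_i>0 \text{ in }\Gamma \text{ for every } i, \label{f1}\\
& f \text{ is concave}, \label{f2}\\
& f>0 \text{ in }\Gamma \text{ and } f=0 \text{ on }\partial\Gamma, \label{f3}\\
& f(t\lambda)\to\infty \text{ as } t\to\infty, \text{ for every }\lambda\in\Gamma. \label{f4}
\end{align}
If $S_k$ is the $k$-th elementary symmetric polynomial, these conditions hold on $\Gamma_k=\{S_1>0,\dots,S_k>0\}$ for $S_k^{1/k}$ and for the hessian quotients (see \cite{Tr})
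\begin{equation}\label{quot}
f=\left(S_k/S_l\right)^{\frac1{k-l}},\qquad 1\leq l<k\leq n.
\end{equation}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$ and let $\theta$ be a smooth symmetric $2$-tensor. We write $\lambda(\theta_u)$ for the eigenvalues of $\theta_u=\theta+\nabla^2u$ relative to $g$, and
$$\cE=\{u\in C^\infty(M)~|~\lambda(\theta_u)\in\Gamma \text{ on } M\}$$
for the set of admissible functions. Given $\psi\in C^\infty(M)$, the problem is to find $u\in\cE$ and $c\in\R$ with
\begin{equation}\label{main}
F[u]=f(\lambda(\theta_u))=e^{\psi+c}.
\end{equation}

For $\theta=g$, this problem was studied by Li \cite{Li} and Delano\"e \cite{De} in nonnegative curvature, and by Urbas \cite{Ur} under further conditions on $f$. Both \cite{De} and \cite{Ur} single out the hessian quotients as an open case. Guan \cite{Gu} and Sz\'ekelyhidi \cite{Sz} obtained a priori estimates in the presence of a sub-solution, and Guo and Song \cite{GS} turned these estimates into a solvability criterion. To state it, let
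$$\sigma=\inf_{u\in\cE}\max_Me^{-\psi}F[u]$$
be their sup-slope. Let $f_\infty(\lambda)$ be the limit of $f$ as a largest entry of $\lambda$ is sent to $+\infty$, and put $F_\infty[u]=f_\infty(\lambda(\theta_u))$. By \cite[Theorem 1.1]{GS}, the solvability of (\ref{main}) is equivalent to each of the conditions
\begin{align}
&e^{-\psi}F_\infty[\underline u]>\sigma \quad\text{for some }\underline u\in\cE, \label{gs1}\\
&\max_Me^{-\psi}F[u]<\min_Me^{-\psi}F_\infty[u]\quad\text{for some } u\in\cE. \label{gs2}
\end{align}
The same theorem shows that a solution is unique up to a constant and has $e^c=\sigma$.

These conditions are trivially satisfied if $f_\infty\equiv\infty$. If $f_\infty$ is finite, as it is for (\ref{quot}), the criterion does not tell whether they can fail. Their complex analogues do fail for the $J$-equation \cite{SW}, and Sz\'ekelyhidi \cite{Sz} expected by analogy that real hessian quotient equations are not always solvable. However, Sroka \cite{Sr} proved that the equation for $S_2/S_1$ on a surface is always solvable. To our knowledge this is the only quotient for which the question has been settled. In higher dimensions, Guan and Sroka \cite{GSr} proved a Jacobi inequality for $S_n/S_l$. There has also been much recent work on interior estimates for $k-l\leq2$, for instance \cite{DZ,LW}, while such estimates are false for $k-l\geq3$ by Lu \cite{Lu}.

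We will replace the sub-solution by a condition on $f$ alone. For $N\geq1$ let
$$\cD_N=\Big\{\lambda\in\Gamma~\Big|~N^{-1}\leq f(\lambda)\leq N,\ \ \sum_jf_j(\lambda)(1+\lambda_j^2)\leq N\Big\}.$$

\begin{definition}\label{osgood}
We say that $f$ satisfies the Osgood condition if for every $N\geq1$ there is a nonincreasing function $\rho:[1,\infty)\to(0,\infty)$ such that
$$\int_1^\infty s\rho(s)\,ds=\infty$$
and $f_i(\lambda)\geq\rho(\lambda_i)$ whenever $\lambda\in\cD_N$ and $\lambda_i\geq1$.
\end{definition}

The condition involves only first derivatives of $f$. It holds if $\lambda_i^2f_i$ has a positive lower bound at the points in question, and it holds whenever $f_\infty\equiv\infty$ (Lemma \ref{bounded}). Our main result is the following.

\begin{theorem}\label{thm1}
Suppose $f$ satisfies (\ref{f1})--(\ref{f4}) and the Osgood condition. Let $(M,g)$ be any closed connected Riemannian manifold of dimension $n$, and let $\theta$ be any smooth symmetric $2$-tensor with $\cE\neq\emptyset$. Then for every $\psi\in C^\infty(M)$ there is $u\in\cE$, unique up to a constant, such that
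$$F[u]=\sigma e^\psi.$$
In particular, (\ref{gs1}) and (\ref{gs2}) always hold.
\end{theorem}

The hessian quotients satisfy the Osgood condition with $\rho(s)$ a multiple of $s^{-2}$. The question of Delano\"e and Urbas therefore has a positive answer for all $n$, $k$ and $l$, without any curvature assumption.

\begin{theorem}\label{thm2}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$ and let $1\leq l<k\leq n$. Suppose $\lambda(\theta_{u_0})\in\Gamma_k$ for some $u_0\in C^\infty(M)$, as is the case for $\theta=g$. Then for every $\psi\in C^\infty(M)$ there are a unique $c\in\R$ and a function $u\in C^\infty(M)$, unique up to a constant, such that
$$\frac{S_k}{S_l}\big(\lambda(\theta+\nabla^2u)\big)=e^{\psi+c},\qquad\lambda(\theta+\nabla^2u)\in\Gamma_k.$$
\end{theorem}

We next consider the converse of Theorem \ref{thm1}. Write $\one_d=(1,\dots,1)\in\R^d$ and $\one=\one_n$. We call $f$ \emph{separable} if $\chi(f(\lambda))=\sum_i\varphi(\lambda_i)$ for $C^1$ functions $\chi$ and $\varphi$, with $\chi'>0$ and $\varphi$ concave. We call $f$ \emph{regular at infinity} if the following holds whenever a sequence in some $\cD_N$ tends to $(\infty,\dots,\infty,\mu)$ with $\mu\in\R^{n-d}$ and $d\geq1$: the function
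\begin{equation}\label{fhat}
\hat f(t,\nu)=f(t_1^{-1},\dots,t_d^{-1},\nu)
\end{equation}
is defined for small $t_i>0$ and $\nu$ near $\mu$, and is $C^{1,\alpha}$ up to the faces $t_i=0$ for some $\alpha\in(0,1)$.

\begin{theorem}\label{thm3}
Suppose $f$ satisfies (\ref{f1})--(\ref{f4}), and let $M$ be any closed connected manifold of dimension $n$.
\begin{enumerate}
\item If $\int_1^\infty sf_1(s,\one_{n-1})\,ds<\infty$, then there are a metric $g$ and $\psi\in C^\infty(M)$ for which (\ref{main}) with $\theta=g$ has no solution.
\item Suppose that $f$ is separable, or that $f$ is regular at infinity, or that $n=2$ and $f$ is homogeneous of degree one. Then (\ref{main}) is solvable on $M$ for all $g$, $\theta$, $\psi$ with $\cE\neq\emptyset$ if and only if $f$ satisfies the Osgood condition.
\end{enumerate}
\end{theorem}

Among the power means, the quotient $S_n/S_{n-1}$ lies exactly at the threshold.

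\begin{corollary}\label{power}
Let $f=(\sum_i\lambda_i^{-p})^{-1/p}$ on $\Gamma_n$, where $p>0$. On any given closed connected $n$-manifold, (\ref{main}) with $\theta=g$ is solvable for all $g$ and $\psi$ if and only if $p\leq1$.
\end{corollary}

We do not know whether the Osgood condition is necessary for an arbitrary $f$. One might hope that the divergence of $\int^\infty sf_1(s,\mu)\,ds$ for all $\mu$ is the exact criterion, but we disprove this for $n\geq3$ in Corollary \ref{oneeig}. In any case, obstructions are exceptional.

\begin{theorem}\label{thm4}
Suppose only that $f$ satisfies (\ref{f1})--(\ref{f4}) and that $\cE\neq\emptyset$. Then the set of $\psi\in C^\infty(M)$ for which (\ref{main}) is solvable is open and dense in the $C^0$ topology. Moreover, for every $\psi\in C^\infty(M)$,
\begin{equation}\label{minmax}
\sup_{u\in\cE}\min_Me^{-\psi}F[u]=\inf_{u\in\cE}\max_Me^{-\psi}F[u].
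\end{equation}
\end{theorem}

The identity (\ref{minmax}) appears in \cite{GS} as a necessary condition for solvability, analogous to semi-stability. Thus it is no restriction in the Riemannian case. None of our results concerns the hermitian case of \cite{GS}.

The main step is a second order estimate. Sroka's estimate on surfaces uses a Jacobi inequality for the largest eigenvalue $\lambda_1$, together with a lower bound for $\lambda_1^2f_1$. We use no Jacobi inequality and never differentiate the equation twice. Instead we compare the first order Taylor remainder of $u$, as a function of two points, with a modulus built from $\rho$. Two-point functions of this type go back to the non-collapsing estimates of Andrews \cite{A} and Andrews, Langford and McCoy \cite{ALM}, and the use of a modulus after doubling the variables follows Ishii and Lions \cite{IL}. The weight in our test function is of the kind used in \cite{Gu,Sz}.

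\section{The continuity method}

In this section we reduce Theorem \ref{thm1} to a second order estimate. The material is essentially known. We give the proofs in order to show that no sub-solution is needed.

We identify symmetric $2$-tensors with self-adjoint endomorphisms, call $X$ admissible if $\lambda(X)\in\Gamma$, and write $F(X)=f(\lambda(X))$. The admissible endomorphisms form an open convex cone, stable under adding nonnegative endomorphisms, on which $F$ is smooth, increasing and concave \cite{CNS}. If $X$ and $W$ are admissible and $We_i=\lambda_ie_i$ for an orthonormal basis $e_i$, then
\begin{equation}\label{conc}
F(X)-F(W)\leq\sum_if_i(\lambda)\big(X(e_i,e_i)-\lambda_i\big).
\end{equation}
The block diagonal part $X^\sharp$ of $X$ with respect to an orthogonal splitting is an average of orthogonal conjugates of $X$. Hence it is admissible and
\begin{equation}\label{pinch}
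F(X^\sharp)\geq F(X).
\end{equation}
Averaging over permutations shows in the same way that
\begin{equation}\label{trace}
S_1(\lambda)>0,\qquad f(\lambda)\leq f\big(n^{-1}S_1(\lambda)\one\big)\qquad\text{for }\lambda\in\Gamma.
\end{equation}

\begin{lemma}\label{alg}
Let $\lambda\in\Gamma$ and $f_i=f_i(\lambda)$.
\begin{enumerate}
\item $\sum f_i\mu_i\geq0$ for all $\mu\in\Gamma$, and $\sum f_i\lambda_i\leq f(\lambda)$.
\item If $f(\lambda)\leq N$, then $\sum f_i\geq c(f,N)>0$.
\item If $\lambda_j\leq0$ or $\lambda_j=\min_i\lambda_i$, then $f_j\geq c(\Gamma)\sum f_i$, where $c(\Gamma)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $0<f(t\mu)\leq f(\lambda)+\sum f_i(t\mu_i-\lambda_i)$ for $t>0$. Letting $t\to\infty$ and $t\to0$ gives (1). Taking $\mu=\one$ and $t$ with $f(t\one)\geq N+1$ gives (2).

Part (3) and its proof are due to Yuan \cite{Yu}. Order $\lambda_1\geq\dots\geq\lambda_n$, so that $f_1\leq\dots\leq f_n$ by concavity and symmetry. This settles the case of a smallest entry. If $\lambda_j\leq0$, then $j\geq2$ and $(\one_{j-1},0,\dots,0)\in\Gamma$. Hence $(\one_{j-1},0,\dots,0,-\delta)\in\Gamma$ for some $\delta=\delta(\Gamma)>0$, and (1) gives $\delta f_n\leq nf_j$.
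\end{proof}

\begin{lemma}\label{bounded}
If every $\cD_N$ is bounded, then $f$ satisfies the Osgood condition. This is the case if $f_\infty\equiv\infty$.
\end{lemma}

\begin{proof}
By (\ref{f3}), a bounded $\cD_N$ is a compact subset of $\Gamma$, so we may take $\rho$ constant. For $\lambda\in\cD_N$ and $T>0$, concavity and Lemma \ref{alg} give $f(1+T,\one_{n-1})\leq2N+TN/(1+\lambda_1^2)$. If the symmetric set $\cD_N$ is unbounded, it follows that $f_\infty(\one)\leq2N$.
\end{proof}

After replacing $\theta$ by $\theta_{u_0}$ for some $u_0\in\cE$, we may assume that $0\in\cE$. Consider the equations
\begin{equation}\label{path}
F[u_t]=e^{\psi_t+c_t},\qquad\psi_t=(1-t)\log F[0]+t\psi,\qquad\max_Mu_t=0,
\end{equation}
and let $\cT$ be the set of $t\in[0,1]$ for which there is a solution $(u_t,c_t)\in\cE\times\R$.

\begin{lemma}\label{open}
The set $\cT$ is open and contains $0$. For all $t\in\cT$,
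$$|c_t|\leq\max_M|\psi-\log F[0]|.$$
\end{lemma}

\begin{proof}
The pair $(0,0)$ is a solution for $t=0$. Let $L$ be the linearization of $F$ at $u_t$. The map $(w,a)\mapsto Lw-aF[u_t]$ from $\{w\in C^{2,\alpha}~|~\int_Mw=0\}\times\R$ to $C^\alpha$ has index zero, and it is injective by the strong maximum principle. Openness follows from the implicit function theorem and elliptic regularity. Finally, $F[u_t]\leq F[0]$ at a maximum point of $u_t$, and $F[u_t]\geq F[0]$ at a minimum point.
\end{proof}

We now fix a solution of (\ref{path}) and drop the parameter, writing $u=u_t$, $h=e^{\psi_t+c_t}$ and $W=\theta_u$. A constant is \emph{uniform} if it depends only on $M,g,\theta,f,\psi$. The letter $C$ and the constants implicit in $O(\cdot)$ will be uniform. In particular $h\geq C^{-1}$ and $\|h\|_{C^2}\leq C$.

At a given point we take an orthonormal basis with $We_i=\lambda_ie_i$, and write
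$$Lw=\sum f_i\nabla^2w(e_i,e_i),\qquad\cF=\sum f_i,\qquad\cH=\sum f_i(1+\lambda_i^2).$$
Choose $\kappa>0$ so that $\theta-\kappa g$ is admissible. By (\ref{pinch}), its diagonal in the basis $e_i$ lies in $\Gamma$. Lemma \ref{alg} then gives
\begin{equation}\label{Lu}
\cF\geq C^{-1},\qquad-C\cF\leq Lu\leq h-\kappa\cF.
\end{equation}
Differentiating the equation in a direction $V$ gives
\begin{equation}\label{diff}
\sum f_i(\nabla_VW)(e_i,e_i)=dh(V).
\end{equation}
Taking $V=\nabla u$ and using the Ricci identity, we obtain
\begin{equation}\label{Lgrad}
L|\nabla u|^2\geq2\sum f_i|\nabla^2u\,e_i|^2-C(1+|\nabla u|^2)\cF.
\end{equation}

The gradient computation below is of a standard type, compare \cite{Ur,Yu}.

\begin{lemma}\label{c1}
$\|u\|_{C^1(M)}\leq C$.
\end{lemma}

\begin{proof}
Let $m=1-\min u$, so that $m\leq m-u\leq2m$, and let $2\alpha$ be the maximum of $|\nabla u|^2/(m-u)$. We claim that $\alpha\leq Cm$. We may assume $\alpha\geq1+2\max|\theta|$. A point where the maximum is attained is also a maximum point of $|\nabla u|^2+2\alpha u$. There, with $e=\nabla u/|\nabla u|$,
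$$\nabla^2u\,e=-\alpha e,\qquad L|\nabla u|^2+2\alpha Lu\leq0.$$
Thus $|\nabla^2u\,e_i|\geq\alpha|\ip{e}{e_i}|$. Since $|\nabla u|^2\leq4\alpha m$, (\ref{Lu}) and (\ref{Lgrad}) give
$$\alpha^2\sum f_i\ip{e}{e_i}^2\leq C\alpha m\cF.$$
On the other hand $(\lambda_i+\alpha)\ip{e}{e_i}=\theta(e,e_i)$, so $\sum_{\lambda_i>0}\ip{e}{e_i}^2\leq\frac14$. By Lemma \ref{alg}(3), $\sum f_i\ip{e}{e_i}^2\geq C^{-1}\cF$. This proves the claim, and so $|\nabla u|\leq Cm$ on $M$.

If $m\geq4$, it follows that $u\leq-m/2$ on a ball of uniform radius. But $\Delta u\geq-C$ by (\ref{trace}), so Green's formula at a maximum point of $u$ gives $\int_M|u|\leq C$. Hence $m\leq C$.
\end{proof}

\section{A two-point maximum principle}

The Osgood condition is not used in this section. Fix a small $r_0\in(0,1]$, depending only on $g$ and less than the injectivity radius. For $0<d(x,y)\leq r_0$ put
$$V=\exp_x^{-1}y,\qquad r=|V|,\qquad v=V/r.$$
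We identify $T_yM$ with $T_xM$ by parallel transport along the minimal geodesic. Define
$$D(x,y)=u(y)-u(x)-du_x(V)+\tfrac12\theta_x(V,V),$$
and $D(x,x)=0$. By Lemma \ref{c1}, there is a uniform $P\geq1$ with $D\leq Pr$.

Given $\xi\in T_xM$ and $\zeta\in T_yM$ with $|\xi|,|\zeta|\leq2$, we move $x$ and $y$ along the geodesics $x(t)=\exp_x(t\xi)$ and $y(t)=\exp_y(t\zeta)$, and put $\eta=\zeta-\xi$. Dots denote covariant derivatives in $t$ at $t=0$. We use the convention $\Rm(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$.

\begin{lemma}\label{geo}
We have
$$\dot V=\eta+O(r^2),\qquad\ddot V=\Rm(\xi,V)\xi+O(r|\eta|+r^2).$$
\end{lemma}

\begin{proof}
Let $\gamma(s,t)=\exp_{x(t)}(sV(t))$ for $s\in[0,1]$, and put $U=\partial_s\gamma$, $J=\partial_t\gamma$, $B=\nabla_tJ$. Then $\nabla_tU=\nabla_sJ$. At $t=0$ we have $|U|=r$. Since $r_0$ is small, a vector field $X$ along $\gamma(\cdot,0)$ that vanishes at both ends satisfies
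\begin{equation}\label{ode}
\max\big(|X|+|\nabla_sX|\big)\leq C\max|\nabla_s^2X-\Rm(U,X)U|.
\end{equation}
The Jacobi equation reads $\nabla_s^2J=\Rm(U,J)U$. Applying (\ref{ode}) to $J-\xi-s\eta$ gives $|J|\leq C$ and $\nabla_sJ=\eta+O(r^2)$. At $s=0$ this is the first formula.

Next, $\nabla_t\nabla_sJ=\nabla_sB+\Rm(J,U)J$, and hence
$$\nabla_s^2B=\nabla_t\big(\Rm(U,J)U\big)+\Rm(U,J)\nabla_sJ-\nabla_s\big(\Rm(J,U)J\big).$$
Expand the right side, using $\nabla_sU=0$. Apart from $\Rm(U,B)U$, every term contains either two factors $U$, or one factor $U$ and one factor $\nabla_sJ$. Since $x(t)$ and $y(t)$ are geodesics, $B$ vanishes at both ends, and (\ref{ode}) gives $\nabla_sB=O(r|\eta|+r^2)$. The second formula follows because $\ddot V=\nabla_t\nabla_sJ$ at $s=0$.
\end{proof}

\begin{lemma}\label{Dvar}
If $\zeta=0$, then $\dot D=-W_x(\xi,V)+O(r^2)$. In general,
\begin{align*}
\ddot D={}&W_y(\zeta,\zeta)-W_x(\xi,\xi)-2W_x(\xi,\eta)-(\nabla_VW)(\xi,\xi)\\
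&+O\big(r|\eta|+r^2+r^2|W_x\xi|\big).
\end{align*}
\end{lemma}

\begin{proof}
Tensors without a subscript are evaluated at $x$. The first claim follows from Lemma \ref{geo} and
$$\dot D=du_y(\zeta)-du(\xi)-\nabla^2u(\xi,V)-du(\dot V)+\tfrac12(\nabla_\xi\theta)(V,V)+\theta(V,\dot V).$$
Differentiating again,
\begin{align*}
\ddot D={}&\nabla^2u_y(\zeta,\zeta)-\nabla^2u(\xi,\xi)-2\nabla^2u(\xi,\dot V)-(\nabla_\xi\nabla^2u)(\xi,V)-du(\ddot V)\\
&+\theta(\eta,\eta)+O(r|\eta|+r^2).
\end{align*}
By the Ricci identity,
$$(\nabla_\xi\nabla^2u)(\xi,V)=(\nabla_V\nabla^2u)(\xi,\xi)-du\big(\Rm(\xi,V)\xi\big),$$
and this curvature term cancels the one in $du(\ddot V)$. Since $\theta_y=\theta+\nabla_V\theta+O(r^2)$, we also have
$$\theta(\eta,\eta)=\theta_y(\zeta,\zeta)-\theta(\xi,\xi)-2\theta(\xi,\eta)-(\nabla_V\theta)(\xi,\xi)+O(r|\eta|+r^2).$$
Substituting these identities and $\dot V=\eta+O(r^2)$ proves the second claim.
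\end{proof}

\begin{definition}
A modulus is a function $\omega\in C^2([0,r_1])$, where $0<r_1\leq r_0$, such that $\omega(0)=\omega'(0)=0$, $\omega''$ is nonincreasing, $\omega''\geq1$, and $\omega(r_1)\geq Pr_1$.
\end{definition}

For constants $\beta\geq1$ and $\epsilon\in(0,1]$ to be chosen, let
$$\phi=\beta\big(u-\min_Mu\big)+\epsilon\big(\max_M|\nabla u|^2-|\nabla u|^2\big).$$
Then $0\leq\phi\leq C\beta$, and by (\ref{Lu}) and (\ref{Lgrad}),
\begin{equation}\label{Lphi}
-L\phi\geq\epsilon\cH+(\beta\kappa-C)\cF-\beta h.
\end{equation}
Given a modulus $\omega$, our test function is
$$Z(x,y)=D(x,y)-\Omega(x,y),\qquad\Omega(x,y)=e^{\phi(x)}\omega(r),\qquad r\leq r_1.$$
It vanishes for $r=0$ and is nonpositive for $r=r_1$.

\emph{For the rest of this section we suppose that $Z$ has a positive maximum, attained at $(x,y)$.} Then $0<r<r_1$. Put
$$q=e^{\phi(x)}\omega''(r),\qquad Q=e^{\phi(x)}\omega'(r)/r.$$
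Since $\omega'$ is increasing and concave, and $\Omega<D\leq Pr$, we have
\begin{equation}\label{qQ}
1\leq q\leq Q,\qquad\tfrac12Qr^2\leq\Omega\leq Qr^2,\qquad Qr\leq2P.
\end{equation}
The quantities $e_i,\lambda_i,f_i,\cF,\cH$ and $L\phi$ are taken at $x$, and we write $v_i=\ip{v}{e_i}$, $\phi_i=d\phi(e_i)$. No constant in this section depends on $\omega$. Until $\beta$ and $\epsilon$ are fixed, $C$ is independent of both, while $C_\beta$ may depend on $\beta$.

\begin{lemma}\label{maxpt}
At the maximum point,
\begin{gather}
(Q-\lambda_i)v_i=r^{-1}\Omega\phi_i+O(r), \label{first}\\
|W_y|\leq CQ,\qquad W_y(v,v)\leq q+C_0r, \label{Wy}
\end{gather}
where $C_0>0$ is uniform. Moreover, for any vectors $\zeta_i=e_i+\eta_i$ with $|\zeta_i|\leq2$,
\begin{equation}\label{second}
\begin{split}
&\sum f_i\big(W_y(\zeta_i,\zeta_i)-\lambda_i\big)-dh(V)\\
&\qquad\leq\Omega L\phi+\sum f_i\big(2\lambda_i\ip{e_i}{\eta_i}+Q|\eta_i+r\phi_iv|^2\big)\\
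&\qquad\quad+C\sum f_i\big(Qr^2+r|\eta_i|+r^2|\lambda_i|+r^2|\phi_i|\big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
For every variation we have $\dot D=\dot\Omega$ and $\ddot D\leq\ddot\Omega$. Write $\phi_\xi=d\phi(\xi)$. Then $\dot\Omega=\Omega\phi_\xi+Q\ip{V}{\dot V}$, and the choice $\xi=e_i$, $\zeta=0$ gives (\ref{first}). By (\ref{qQ}) and Lemma \ref{geo},
\begin{align*}
\ddot\Omega&=\Omega\big(\nabla^2\phi(\xi,\xi)+\phi_\xi^2\big)+2Q\phi_\xi\ip{V}{\dot V}+Q|\dot V|^2\\
&\qquad-(Q-q)\ip{v}{\dot V}^2+Q\ip{V}{\ddot V}\\
&\leq\Omega\nabla^2\phi(\xi,\xi)+Q|\dot V+\phi_\xi V|^2+CQr^2\\
&\leq\Omega\nabla^2\phi(\xi,\xi)+Q|\eta+r\phi_\xi v|^2+CQr^2+Cr^2|\phi_\xi|.
\end{align*}
For $\xi=0$ and $|\zeta|=1$, Lemma \ref{Dvar} gives $W_y(\zeta,\zeta)\leq\ddot\Omega+Cr\leq CQ$. As $W_y$ has positive trace, $|W_y|\leq CQ$. If in addition $\zeta=v$, then $V(t)=(r+t)v$ and $\ddot\Omega=q$. This proves (\ref{Wy}). To obtain (\ref{second}), take $\xi=e_i$ and $\zeta=\zeta_i$, multiply by $f_i$, sum over $i$, and use (\ref{diff}).
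\end{proof}

We will use (\ref{second}) twice. The first choice of $\zeta_i$ is a small rotation of the basis $e_i$.

\begin{proposition}\label{stepone}
There are uniform constants $\beta$, $\epsilon$ and $Q_0\geq1$ such that, if $\omega''\geq Q_0$, then
$$\sum f_i\big(1+\lambda_i^2+\phi_i^2+Q^2v_i^2\big)\leq C.$$
\end{proposition}

\begin{proof}
Let $a=\beta\nabla u(x)$ and $a_i=\ip{a}{e_i}$. Then $\phi_i=a_i+b_i$ with $|b_i|\leq C\epsilon(1+|\lambda_i|)$. By (\ref{first}) and (\ref{qQ}),
\begin{equation}\label{vi}
|\phi_i|+Q|v_i|\leq C_\beta(1+|\lambda_i|).
\end{equation}
It therefore suffices to bound $\cH$.

The endomorphism $\Lambda\xi=\ip{\xi}{v}a-\ip{\xi}{a}v$ is skew-symmetric, so the vectors $\zeta_i=e^{r\Lambda}e_i$ are orthonormal. By (\ref{conc}), applied to $X=e^{-r\Lambda}W_ye^{r\Lambda}$, the left side of (\ref{second}) is at least
$$h(y)-h(x)-dh(V)\geq-Cr^2.$$
For the right side we have $|\eta_i|\leq C_\beta r$, $2\ip{e_i}{\eta_i}=-|\eta_i|^2$ and
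$$|\eta_i-r(v_ia-a_iv)|\leq C_\beta r^2.$$
Thus $a_i$ cancels in $\eta_i+r\phi_iv$. Using (\ref{vi}) and $r\leq2P/Q$, we get
$$|\eta_i+r\phi_iv|^2\leq3r^2b_i^2+C_\beta r^2(v_i^2+r^2)\leq r^2\big(C\epsilon^2+C_\beta Q^{-2}\big)(1+\lambda_i^2).$$
Since $\cF\geq C^{-1}$, inequality (\ref{second}) now yields
$$-\Omega L\phi\leq CQr^2(\cF+\epsilon^2\cH)+C_\beta r^2\cH.$$
Divide by $\Omega\geq\frac12Qr^2$ and use (\ref{Lphi}). There is a uniform $C_1\geq1$, independent of $\beta$ and $\epsilon$, such that
$$\epsilon\cH+\beta\kappa\cF\leq\beta h+C_1\cF+C_1\epsilon^2\cH+C_\beta Q^{-1}\cH.$$
Choose $\epsilon=1/(4C_1)$, $\beta=1+C_1/\kappa$, and then $Q_0=1+4C_\beta/\epsilon$. Since $Q\geq\omega''(r)\geq Q_0$, we obtain $\cH\leq2\beta h/\epsilon$.
\end{proof}

We fix these values of $\beta$, $\epsilon$ and $Q_0$. The second choice of $\zeta_i$ is a perturbation of the projection of $e_i$ onto $v^\perp$. It shows that $f$ gains very little when one eigenvalue is raised from about $q$ to about $Q$.

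\begin{proposition}\label{steptwo}
There are uniform constants $\tau\in(0,1]$ and $A>0$ with the following property. If $\omega''\geq Q_0$, then there is $\mu=(\mu_2,\dots,\mu_n)$ such that $\tau r|\mu_j|\leq1$, $(q+C_0r,\mu)\in\Gamma$, and
\begin{equation}\label{gain}
h(y)\leq f(q+C_0r,\mu)\leq f(Q+C_0r,\hat\mu)<h(y)+Ar,
\end{equation}
where $\hat\mu_j=\mu_j+\frac12\tau r(1+\mu_j^2)$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $v^\perp$, let $Y=\Pi W_y\Pi$, and let $\mu_j$ be the eigenvalues of $Y$ on $v^\perp$. By (\ref{pinch}) and (\ref{Wy}), $(q+C_0r,\mu)$ lies in $\Gamma$ and the first inequality in (\ref{gain}) holds. The second follows from (\ref{f1}).

By (\ref{qQ}) and (\ref{Wy}), we can choose a uniform $\tau\in(0,1]$ with $\tau r|Y|\leq1$ and $\tau Qr\leq\frac14$. Take
$$\zeta_i=(I+\tau rY)\Pi e_i,\qquad\eta_i=-v_iv+\tau rYe_i.$$
Then $|\zeta_i|\leq2$. Since $2I+\tau rY\geq I$,
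$$W_y(\zeta_i,\zeta_i)=\ip{Y(I+\tau rY)^2e_i}{e_i}\geq\ip{Ye_i}{e_i}+\tau r|Ye_i|^2.$$
Put $m_i=1+\lambda_i^2+\phi_i^2+Q^2v_i^2$. By (\ref{first}) and $\Omega\leq Qr^2$,
$$|\lambda_iv_i^2-Qv_i^2|\leq rQ|v_i||\phi_i|+Cr\leq Crm_i.$$
Using also $Ye_i\perp v$, we obtain
\begin{align*}
2\lambda_i\ip{e_i}{\eta_i}&=-2\lambda_iv_i^2+2\tau r\lambda_i\ip{Ye_i}{e_i}\\
&\leq-2Qv_i^2+\tfrac14\tau r|Ye_i|^2+Crm_i,\\
Q|\eta_i+r\phi_iv|^2&=Q(v_i-r\phi_i)^2+Q\tau^2r^2|Ye_i|^2\\
&\leq Qv_i^2+\tfrac14\tau r|Ye_i|^2+Crm_i.
\end{align*}
By Proposition \ref{stepone}, $\sum f_im_i\leq C$. Hence the last sum in (\ref{second}) is at most $Cr$, and $\Omega L\phi\leq Cr$ by (\ref{Lphi}) and (\ref{qQ}). Also $|dh(V)|\leq Cr$. Thus (\ref{second}) gives
$$\sum f_i\Big(Qv_i^2+\ip{Ye_i}{e_i}+\tfrac12\tau r|Ye_i|^2-\lambda_i\Big)\leq Cr.$$
The endomorphism
$$X=(Q+C_0r)\,v\otimes v+Y+\tfrac12\tau r(\Pi+Y^2)$$
has eigenvalues $(Q+C_0r,\hat\mu)\in\Gamma$. Since $\cF\leq C$, it satisfies $\sum f_i(X(e_i,e_i)-\lambda_i)\leq Cr$. By (\ref{conc}), $F(X)\leq h(x)+Cr$, which is less than $h(y)+Ar$ for a uniform $A$.
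\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

Suppose now that $f$ satisfies the Osgood condition. We will construct a modulus for which (\ref{gain}) is impossible. This is not circular, because $P,C_0,Q_0,\tau,A$ and the bound for $\phi$ do not depend on $\omega$.

Choose uniform constants $N,K\geq1$ with
\begin{equation}\label{NK}
N^{-1}\leq h\leq N-A,\qquad\tau(N-1)\geq8A,\qquad e^\phi+C_0\leq K,
\end{equation}
and let $\rho$ be given by Definition \ref{osgood} for this $N$.

\begin{lemma}\label{modulus}
There are a continuous function $\tilde\rho:[1,\infty)\to(0,\infty)$ and a modulus $\omega$ with $\omega''\geq Q_0$, both independent of the solution $u$, such that
\begin{gather}
\tilde\rho(s)\leq\min\big\{\rho(Ks),\,(2K^2s^2)^{-1}\big\}, \label{rhot}\\
\int_{\omega''(r)}^{\omega'(r)/r}\tilde\rho(s)\,ds\geq Ar\qquad\text{for }0<r\leq r_1. \label{mod}
\end{gather}
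\end{lemma}

\begin{proof}
Let $\rho_1(s)$ be the right side of (\ref{rhot}). It is positive and nonincreasing, and $\int_1^\infty s\rho_1\,ds=\infty$. Indeed, either $\rho_1(s)=\rho(Ks)$ for all large $s$, or there are arbitrarily large $b$ with $\rho_1(b)=(2K^2b^2)^{-1}$, and then $\int_{b/2}^bs\rho_1\,ds\geq3/(16K^2)$.

Put $\tilde\rho(s)=s^{-1}\int_s^{2s}\rho_1$. This function is continuous and nonincreasing, and $\rho_1(2s)\leq\tilde\rho(s)\leq\rho_1(s)$. The function $E(s)=\int_s^\infty\tilde\rho$ is finite, convex, and strictly decreasing to $0$. Its inverse $G:(0,E(1)]\to[1,\infty)$ is convex and decreasing, and
$$\int_0^{E(1)}G=\int_1^\infty s\tilde\rho(s)\,ds=\infty.$$

Let $r_1=\min\{r_0,E(Q_0)/(4A)\}$. For $\delta\in(0,r_1]$ define $\omega$ by
$$\omega''(r)=G\big(2A(r+\delta)\big),\qquad\omega(0)=\omega'(0)=0.$$
Then $\omega''$ is decreasing and at least $Q_0$. Since $\omega(r_1)\geq\frac12r_1\omega'(r_1)\to\infty$ as $\delta\to0$, we can fix $\delta$ so that $\omega$ is a modulus. By Jensen's inequality, $\omega'(r)/r\geq G(2A(r/2+\delta))$. Hence $E(\omega''(r))-E(\omega'(r)/r)\geq Ar$, which is (\ref{mod}).
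\end{proof}

\begin{proposition}\label{c2}
$|\nabla^2u|\leq C$ on $M$.
\end{proposition}

\begin{proof}
Use the modulus of Lemma \ref{modulus}, and suppose that $Z$ has a positive maximum. We take the notation of Proposition \ref{steptwo}. By (\ref{mod}), there is an increasing $C^1$ function $s(z)$, $z\in[0,1]$, with
$$s(0)=\omega''(r),\qquad s(1)=\omega'(r)/r,\qquad\tilde\rho(s)s'\geq Ar.$$
Join the two points in (\ref{gain}) by the path
$$\gamma_1(z)=e^{\phi(x)}s(z)+C_0r,\qquad\gamma_j(z)=\mu_j+\tfrac12z\tau r(1+\mu_j^2)\quad(j\geq2).$$
Every component is increasing. So $\gamma$ stays in $\Gamma$, and $N^{-1}\leq f(\gamma)\leq N$ by (\ref{gain}) and (\ref{NK}). We have $1\leq\gamma_1\leq Ks$ and $\gamma_1'\geq s'$. For $j\geq2$, the bounds $\tau r\leq1$ and $\tau r|\mu_j|\leq1$ give $|\gamma_j|\leq\frac12+\frac32|\mu_j|$, and hence
$$\gamma_j'\geq\tfrac18\tau r(1+\gamma_j^2).$$

We claim that $\frac{d}{dz}f(\gamma)\geq Ar$ for each $z$. There are two cases.
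\begin{enumerate}
\item Suppose $f_1(\gamma)\geq\tilde\rho(s)$. Then $\frac{d}{dz}f(\gamma)\geq\tilde\rho(s)s'\geq Ar$.
\item Suppose $f_1(\gamma)<\tilde\rho(s)$. By (\ref{rhot}), $f_1(\gamma)<\rho(\gamma_1)$ and $f_1(\gamma)(1+\gamma_1^2)<1$. The first inequality shows that $\gamma\notin\cD_N$. The second then gives $\sum_{j\geq2}f_j(\gamma)(1+\gamma_j^2)>N-1$. Therefore
$$\frac{d}{dz}f(\gamma)\geq\tfrac18\tau r(N-1)\geq Ar.$$
\end{enumerate}
Integrating over $[0,1]$ contradicts (\ref{gain}).

Thus $Z\leq0$. For any unit vector $v\in T_xM$,
$$D(x,\exp_x(rv))=\tfrac12r^2W_x(v,v)+o(r^2).$$
Letting $r\to0$ gives $W_x(v,v)\leq K\omega''(0)$. As $W$ has positive trace, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{c2}, Lemma \ref{open} and (\ref{f3}), the eigenvalues of $\theta_{u_t}$ stay in a fixed compact subset of $\Gamma$ for $t\in\cT$. So (\ref{path}) is concave and uniformly elliptic. Together with Lemma \ref{c1}, the Evans--Krylov and Schauder estimates \cite[Chapters 6 and 17]{GT} bound $u_t$ in every $C^k$ norm. Hence $\cT$ is closed, and $1\in\cT$. Uniqueness and the identity $e^c=\sigma$ are part of \cite[Theorem 1.1]{GS}.
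\end{proof}

Theorem \ref{thm2} follows from Theorem \ref{thm1} and the next lemma.

\begin{lemma}
The hessian quotients (\ref{quot}) satisfy the Osgood condition on $\Gamma_k$.
\end{lemma}

\begin{proof}
Let $q_j=S_j/S_{j-1}$ for $1\leq j\leq k$. On $\Gamma_k$ these functions are positive, increasing, concave and homogeneous of degree one, and $q_1\geq\dots\geq q_k$ by Newton's inequalities. Since $f^{k-l}=q_{l+1}\cdots q_k$, we have $q_k\leq f$ and
\begin{equation}\label{fq}
f_i\geq\frac{f}{nq_k}\,\partial_iq_k\geq\frac1n\,\partial_iq_k.
\end{equation}
Concavity and homogeneity give $\sum_i\partial_iq_k\geq q_k(\one)\geq1/n$. Summing the first inequality in (\ref{fq}), we find that $q_k\geq(nN)^{-2}$ on $\cD_N$.

Fix $i$, and let $s_j$ be the $j$-th elementary symmetric polynomial of the entries other than $\lambda_i$. On $\Gamma_k$ we have $s_{k-1},s_{k-2}>0$ and
$$q_k=\frac{s_k+\lambda_is_{k-1}}{s_{k-1}+\lambda_is_{k-2}}\leq\frac{s_{k-1}}{s_{k-2}},$$
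since the right side is the limit of $q_k$ as $\lambda_i\to\infty$. Newton's inequality $s_ks_{k-2}\leq\frac{k-1}{k}s_{k-1}^2$ gives, for $\lambda_i\geq1$,
$$\partial_iq_k=\frac{s_{k-1}^2-s_ks_{k-2}}{(s_{k-1}+\lambda_is_{k-2})^2}\geq\frac1k\Big(1+\frac{\lambda_i}{q_k}\Big)^{-2}.$$
By (\ref{fq}), $f_i\geq c(n,N)\lambda_i^{-2}$ whenever $\lambda\in\cD_N$ and $\lambda_i\geq1$.
\end{proof}

\section{Obstructed equations}

In this section we prove Theorem \ref{thm3} and Theorem \ref{thm4}. All our obstructions come from a function with a conical singularity along a totally geodesic torus.

\begin{proposition}\label{obst}
Let $1\leq d\leq n-1$ and $\mu\in\R^{n-d}$. Suppose there are $K\geq1$ and a positive, continuous, integrable function $R$ on an interval $(0,r_*)$ such that, for all small $r>0$, the vector $(R(r),r^{-1}\one_{d-1},\mu)$ lies in $\Gamma$ and
\begin{equation}\label{fast}
f\big(R(r),r^{-1}\one_{d-1},\mu\big)\geq H-Kr,\qquad H=\lim_{T\to\infty}f(T\one_d,\mu)<\infty.
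\end{equation}
Then every closed connected $n$-manifold $M$ carries smooth $g$, $\theta$, $\psi$ with $0\in\cE$ for which (\ref{main}) has no solution. If $\mu=\one_{n-d}$, one can take $\theta=g$.
\end{proposition}

\begin{proof}
Choose $T_0\geq1$ and $\delta>0$ with $(T_0-\delta,T_0\one_{d-1},\mu)\in\Gamma$, taking $T_0=1$ if $\mu=\one_{n-d}$. By (\ref{f4}), there is $T\geq T_0$ with $f(T\one_d,\mu+T\one_{n-d})\geq H+1$. For $\nu\in[T,\infty)^d$ we have $f(\nu,\mu)\leq H$, so concavity gives
\begin{equation}\label{tang}
f(\nu,\mu+tT\one_{n-d})\geq f(\nu,\mu)+t,\qquad0\leq t\leq1.
\end{equation}
Choose a nonnegative function $p\in C^1((0,\infty))$ such that $p'\geq-\delta$, $p=0$ on some interval $[b,\infty)$, and
$$p(r)=KT+\int_0^r(R+T)\qquad\text{for small }r.$$

The torus $\mathbb T^{n-d}$ embeds in $\R^n$ with trivial normal bundle. Hence $M$ contains an open set diffeomorphic to $\R^d\times\mathbb T^{n-d}$, with coordinates $(z,y)$. Put $r=|z|$. Choose $g$ and an admissible $\theta$ on $M$ such that, for $r\leq b+1$,
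$$g=|dz|^2+e^{r^2}\sum dy_j^2,\qquad\theta=T_0|dz|^2+e^{r^2}\sum\mu_j\,dy_j^2.$$
Here $\theta$ is extended by taking a convex combination with $g$, so that $\theta=g$ if $\mu=\one_{n-d}$. The torus $\Sigma=\{z=0\}$ is totally geodesic.

Let $w=-\int_r^\infty p$, extended by zero to $M$. It is continuous on $M$ and $C^2$ on $M\setminus\Sigma$. For $0<r\leq b+1$,
$$\lambda(\theta_w)=\big(T_0+p',\ (T_0+p/r)\one_{d-1},\ \mu+rp\one_{n-d}\big)\in\Gamma.$$
For small $r$, (\ref{tang}) with $t=Kr$ and (\ref{fast}) give $F[w]\geq H$. Since $F[w]$ is continuous and positive on $M\setminus\Sigma$, we can choose $\psi\in C^\infty(M)$ with
$$e^\psi=H\ \text{ on }\Sigma,\qquad e^\psi\leq F[w]\ \text{ on }M\setminus\Sigma.$$

Suppose $(u,c)$ solves (\ref{main}). At a maximum point of $u|_\Sigma$ we have $\theta_u\leq\theta$ on $T\Sigma$. By (\ref{pinch}), $F[u]\leq f(T'\one_d,\mu)<H$ at this point for some large $T'$. Hence $c<0$.

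On the other hand, $w=w|_\Sigma+KT|z|+o(|z|)$ near $\Sigma$ and $u$ is smooth, so the minimum of $u-w$ is not attained on $\Sigma$. At a minimum point, $F[u]\geq F[w]\geq e^\psi$. Hence $c\geq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Under the hypothesis of (1), $H=\lim_{s\to\infty}f(s,\one_{n-1})$ is finite. Let $R$ be the inverse of the function $s\mapsto H-f(s,\one_{n-1})$, $s>1$. Its integral equals $\int_1^\infty sf_1(s,\one_{n-1})\,ds<\infty$. So Proposition \ref{obst} applies with $d=1$, $\mu=\one_{n-1}$ and $K=1$.

In (2), the Osgood condition is sufficient by Theorem \ref{thm1}. For the converse we treat the three classes in turn.

\medskip

\noindent\emph{Separable $f$.} Here $f_i=\varphi'(\lambda_i)/\chi'(f)$. If $\int_1^\infty s\varphi'\,ds=\infty$, the Osgood condition holds with $\rho$ a multiple of $\varphi'$. Otherwise $\varphi(\infty)$ is finite, and $\varphi(\infty)+(n-1)\varphi(1)\leq n\varphi(T)$ for large $T$. Thus $f(\one)\leq f(s,\one_{n-1})\leq f(T\one)$ for $s\geq1$. It follows that $f_1(s,\one_{n-1})\leq C\varphi'(s)$, and (1) applies.

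\medskip

\noindent\emph{Homogeneous $f$ with $n=2$.} By (1), it suffices to deduce the Osgood condition from $\int_1^\infty sf_1(s,1)\,ds=\infty$. Let $\lambda\in\cD_N$. If $\lambda_1\geq2N^2$, Euler's identity gives $f_2\lambda_2=f-f_1\lambda_1\geq1/(2N)$. So $\lambda_2\geq1/(2N^2)$, and
$$f_1(\lambda)=f_1(\lambda_1/\lambda_2,1)\geq f_1(2N^2\lambda_1,1).$$
If $1\leq\lambda_1\leq2N^2$, then $f_1(\lambda)$ has a positive lower bound, by Lemma \ref{alg} when $\lambda_1\leq\lambda_2$ and by compactness otherwise. Hence we may take $\rho(s)$ to be a multiple of $f_1(2N^2s,1)$.

\medskip

\noindent\emph{$f$ regular at infinity.} Suppose the Osgood condition fails. Then there are $N$, an index $i$ and a sequence in $\cD_N$ along which $\lambda_i\geq1$ and $\lambda_i^2f_i\to0$. By Lemma \ref{alg}(2) and (3), the smallest entry is bounded on $\cD_N$. After permuting the entries and passing to a subsequence, the sequence tends to $(\infty,\dots,\infty,\mu)$ with $\mu\in\R^{n-d}$ and $d\leq n-1$. Also $d\geq1$, since otherwise the limit would be a point of $\Gamma$ where $f_i=0$. Let $\hat f$ be as in (\ref{fhat}).

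If $i\leq d$, we may assume $i=1$. Then $\partial_{t_1}\hat f(0,\mu)=0$, so
$$\hat f(t_1,r\one_{d-1},\mu)\geq\hat f(0,\mu)-C(t_1^{1+\alpha}+r).$$
Proposition \ref{obst} applies with $R(r)=r^{-1/(1+\alpha)}$.

If $i>d$, we may assume $i=d+1$ and write $\mu=(\mu_1,\mu')$, where $\mu_1\geq1$. Along the sequence $f_j\to0$ for all $j\leq d+1$, so $d+1\leq n-1$ by Lemma \ref{alg}(2). We also have $\partial_{\nu_1}\hat f(0,\mu)=0$. For fixed $s\geq\mu_1$, concavity gives
$$f(T\one_d,s,\mu')\leq f(T\one_d,\mu)+(s-\mu_1)f_{d+1}(T\one_d,\mu),$$
and the right side tends to $\hat f(0,\mu)$ as $T\to\infty$. By monotonicity, $\lim_{T\to\infty}f(T\one_{d+1},\mu')=\hat f(0,\mu)$. Since $f(\mu_1,r^{-1}\one_d,\mu')\geq\hat f(0,\mu)-Cr$, Proposition \ref{obst} applies with $d+1$ and $\mu'$ in place of $d$ and $\mu$, and with $R\equiv\mu_1$.
\end{proof}

The function in Corollary \ref{power} has $f_i=f^{p+1}\lambda_i^{-p-1}$. So the corollary follows from Theorem \ref{thm1} if $p\leq1$, and from Theorem \ref{thm3}(1) if $p>1$.

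The next example shows that it is not enough to send one eigenvalue to infinity at a time.

\begin{corollary}\label{oneeig}
Let $n\geq3$ and define $f$ on $\Gamma_n$ by
$$\frac1f=\Big(\sum_i\lambda_i^{-2}\Big)^{1/2}+\frac1{S_1}.$$
Then $f$ satisfies (\ref{f1})--(\ref{f4}), and $\int_1^\infty sf_1(s,\mu)\,ds=\infty$ for all $\mu\in(0,\infty)^{n-1}$. Nevertheless, every closed connected $n$-manifold carries $g$ and $\psi$ for which (\ref{main}) with $\theta=g$ has no solution.
\end{corollary}

\begin{proof}
The function $(a,b)\mapsto(a^{-1}+b^{-1})^{-1}$ is concave and increasing for $a,b>0$. So $f$ is concave, and the other structure conditions are clear. The integral diverges because $f_1\geq f^2/S_1^2$. Finally,
$$f(r^{-1/2},r^{-1},\one_{n-2})=(n-2)^{-1/2}+O(r).$$
Hence Proposition \ref{obst} applies with $d=2$, $H=(n-2)^{-1/2}$ and $R(r)=r^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
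Openness follows from the criterion (\ref{gs2}) of Guo and Song, which is preserved by $C^0$-small changes of $\psi$.

For density, assume $0\in\cE$ and put
$$f^\varepsilon=\big(f^{-1}+\varepsilon S_1^{-1/2}\big)^{-1},\qquad0<\varepsilon\leq1.$$
As in the previous proof, $f^\varepsilon$ satisfies (\ref{f1})--(\ref{f4}) on $\Gamma$. Moreover,
$$\sum_if_i^\varepsilon\lambda_i^2\geq\frac\varepsilon2(f^\varepsilon)^2S_1^{-3/2}|\lambda|^2\geq c(n)\,\varepsilon(f^\varepsilon)^2|\lambda|^{1/2},$$
so the sets $\cD_N$ of $f^\varepsilon$ are bounded. By Lemma \ref{bounded} and Theorem \ref{thm1}, there are $u_\varepsilon\in\cE$ and $c_\varepsilon\in\R$ with $f^\varepsilon(\lambda(\theta_{u_\varepsilon}))=e^{\psi+c_\varepsilon}$.

The values $f^\varepsilon(\lambda(\theta))$ lie in a fixed compact subset of $(0,\infty)$, so $c_\varepsilon$ is bounded independently of $\varepsilon$ by Lemma \ref{open}. Since $F[u_\varepsilon]\geq e^{\psi+c_\varepsilon}$, (\ref{trace}) and $f(0)=0$ give a positive lower bound for $S_1(\lambda(\theta_{u_\varepsilon}))$, independent of $\varepsilon$. Hence $0\leq e^{-\psi-c_\varepsilon}-F[u_\varepsilon]^{-1}\leq C\varepsilon$, and for small $\varepsilon$,
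\begin{equation}\label{approx}
0\leq\log F[u_\varepsilon]-\psi-c_\varepsilon\leq C\varepsilon.
\end{equation}
Thus $u_\varepsilon$ solves (\ref{main}) with $\psi$ replaced by the smooth function $\log F[u_\varepsilon]-c_\varepsilon$, which tends to $\psi$ uniformly. This proves density.

By (\ref{approx}), the left side of (\ref{minmax}) is at least $e^{c_\varepsilon}$ and the right side is at most $e^{c_\varepsilon+C\varepsilon}$. Letting $\varepsilon\to0$ gives one inequality. For the other, let $u,w\in\cE$. At a minimum point of $u-w$ we have $F[u]\geq F[w]$, and so $\max_Me^{-\psi}F[u]\geq\min_Me^{-\psi}F[w]$.
\end{proof}

\end{document}
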